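\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\sg}{\sigma}
\newcommand{\Lb}{\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}

\title{Universality of Coupled GUE-minor Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
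Adler and van Moerbeke showed that two GUE-minor processes, coupled by finitely many inequalities, describe the domino tilings of two finitely overlapping Aztec diamonds. We prove that an extension of their process is universal. Consider dimers on a planar bipartite graph in which a piece of the honeycomb or square lattice forms a neck between two reentrant corners, offset by $\rho$ columns and crossed by $r$ filaments. Away from the neck, the graph and its weights are arbitrary. We show that every nondegenerate diffusive limit of the particles between the corners is given by the spectra of two GUE-matrices whose $r\times r$ minors differ by a sum of $\rho$ positive matrices of rank one. The convergence holds in total variation. For equal variances the limit is the discrete tacnode process of Adler, Johansson and van Moerbeke. This answers their universality question for such necks, and covers the skew-Aztec rectangles they left open. A one-sided version extends the GUE universality theorem of Aggarwal and Gorin to dominos and to arbitrary planar surroundings.
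\end{abstract}

\section{Introduction}

Where the arctic curve of a random tiling touches a straight side of the domain, the tiles of one type form a triangular interlacing array. Johansson and Nordenstam \cite{JN} and Okounkov and Reshetikhin \cite{OR} identified its limit with the spectra of the principal minors of a GUE-matrix, whose joint law is due to Baryshnikov \cite{Bar}. Gorin and Panova \cite{GP} and Novak \cite{No} treated trapezoids with general dents. Aggarwal and Gorin \cite{AG} then proved the result for lozenge tilings of general simply connected domains, and proposed dominos as a next case.

When two such points face each other, the array becomes doubly interlacing. This was first seen in \cite{ACJvM}, for two Aztec diamonds with overlap $\rho$. Adler and van Moerbeke \cite{AvM1} proved that the limit is a pair of GUE-minor processes conditioned on $\rho$ inequalities. Adler, Johansson and van Moerbeke later found a larger family, the {\em discrete tacnode process}, in which a strip of width $\rho$ carries $r$ particles per line. They obtained it for hexagons with two cuts \cite{AJvM1,AJvM2} and for skew-Aztec rectangles with $\rho\ge r$ \cite{AJvM3}. In \cite{AJvM3} they conjectured the same limit for the remaining rectangles, and asked whether the process is universal; see also \cite{AvM3}. Some of its joint densities are computed in \cite{AvM2}, and a further scaling limit in \cite{AvM4}. All these results rest on exact kernels for particular domains. Huang's recent analysis of general polygons \cite{Hu} assumes a connected liquid region, whereas here two liquid regions touch.

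In this paper we remove the dependence on the domain. We compare the following two models. Vectors are written in decreasing order, $|z|$ is the sum of the entries of $z$, and $\Delta(z)=\prod_{a<b}(z_a-z_b)$. We write $z\prec z'$ if $z'_1>z_1>z'_2>z_2>\cdots$, where $z'$ has as many entries as $z$, or one more. The GUE has density proportional to $e^{-\tr X^2/2}$.

\bigbreak
{\bf I. Two coupled GUE-matrices:} Fix integers $r\ge1$, $\rho\ge0$ and reals $\beta\in\R$, $\sg_A,\sg_B>0$. Choose an $r\times r$ Hermitian matrix $Y_0$ and vectors $V_1,\dots,V_\rho\in\mathbb C^r$ with Lebesgue density proportional to
\begin{equation}\label{mat}
\exp\Bigl(-\frac{\tr(Y_\rho-\beta)^2}{2\sg_A^2}-\frac{\tr(Y_0+\beta)^2}{2\sg_B^2}\Bigr),\qquad\text{where }Y_u=Y_0+\sum_{i=1}^uV_iV_i^*.
\end{equation}
Extend $Y_\rho$ to an infinite Hermitian matrix $A$ by independent entries, distributed as those of $\beta+\sg_A\,$GUE. Extend $Y_0$ to $B$ in the same way, using $-\beta+\sg_B\,$GUE. With $A^{(k)}$ the principal minor of size $k$, put
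$$z^{(-j)}=\spec B^{(r+j)},\qquad z^{(u)}=\spec Y_u\quad(0\le u\le\rho),\qquad z^{(\rho+j)}=\spec A^{(r+j)}\quad (j\ge0).$$
Level $u$ has $n_u=r+(u-\rho)_++(-u)_+$ points, and
\begin{equation}\label{inter}
\cdots\succ z^{(-1)}\succ z^{(0)}\prec z^{(1)}\prec\cdots\prec z^{(\rho)}\prec z^{(\rho+1)}\prec\cdots.
\end{equation}
For $r=\rho$, the matrix $Y_\rho-Y_0$ has Lebesgue reference measure on the positive cone. So $A$ and $B$ are then independent shifted GUE-matrices, conditioned on the single matrix inequality $A^{(\rho)}>B^{(\rho)}$.

\bigbreak
{\bf II. Dimers on a planar graph with a neck:} Fix $\eps\in\{0,1\}$. Arrange columns $\dots,u^-,u^+,(u+1)^-,\dots$ from left to right; the columns $u^\pm$ form {\em level} $u$. The vertices of a column have heights in $\Z$ or in $\Z+\frac12$. {\em Links} join height $x$ in $(u-1)^+$ to heights $x\pm\frac12$ in $u^-$. {\em Rungs} join height $x$ in $u^-$ to heights $x\pm\frac\eps2$ in $u^+$. For $\eps=0$ this is the honeycomb lattice (lozenges), and all weights are $1$. For $\eps=1$ it is the square lattice turned by $45^\circ$ (dominos). Then links have weight $1$, ascending rungs weight $q$, and descending rungs weight $1-q$.\footnote{The usual weights, $a$ on ascending and $1$ on descending edges, correspond to $q=a^2/(1+a^2)$. To see this, multiply the weights of all edges at the vertex of height $x$ in column $u^\pm$ by $a^{\pm x}$.}

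A {\em neck} of depth $N$ is the subgraph induced by nonempty intervals in the columns $(-N)^-,\dots,(\rho+N)^+$, whose ends move as follows from left to right:
\begin{equation}\label{table}
\begin{array}{l|l|l}
&\text{top end}&\text{bottom end}\\ \hline
\text{from }(u-1)^+\text{ to }u^-&-\frac12\text{ if }u\le0,\ \ +\frac12\text{ if }u>0&+\frac12\text{ if }u\le\rho,\ \ -\frac12\text{ if }u>\rho\\[2pt]
\text{from }u^-\text{ to }u^+&+\frac\eps2\text{ if }u<0,\ \ -\frac\eps2\text{ if }u>0&-\frac\eps2\text{ if }u<\rho,\ \ +\frac\eps2\text{ if }u>\rho
\end{array}
\end{equation}
The top end may jump arbitrarily from $0^-$ to $0^+$, and the bottom end from $\rho^-$ to $\rho^+$. These are the two corners.

A finite bipartite graph $G$ with positive edge weights {\em contains the neck} if two conditions hold.
\begin{itemize}
\item $G$ is the union of the neck and two disjoint graphs $G_B$ and $G_A$, which meet the neck exactly in its first and last column respectively.
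\item $G$ can be drawn on the sphere with the neck inside a disc and $G_A,G_B$ outside. The boundary circle meets $G$ only in the vertices of the two end columns, in their natural order.
\end{itemize}
Nothing else is required of $G_A$ and $G_B$. They may have any size, any number of holes and any weights.

Assume that $G$ has a perfect matching, and pick one with probability proportional to its weight. The matched rungs are the {\em particles}. Let $z^{(u)}$ list the heights of their right endpoints at level $u$. The rungs at level $0$ disconnect $G$, so a colour count shows that the number $r$ of particles at that level is deterministic. We call $(r,\rho)$ the {\em type} of the neck. Double Aztec diamonds, skew-Aztec rectangles and, after a reflection, hexagons with two cuts all contain necks.

\bigbreak
We now state the results. The first concerns model {\bf I}. Let $\Gamma_0$ be a small circle about $0$, and $L$ an upward vertical line to its right. Put $\mathbb H^m(y)=\mathbf 1_{y\ge0}\,y^{m-1}/(m-1)!$ for $m\ge1$, and $\mathbb H^m=0$ otherwise. Define
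$$E_A(w,y)=e^{\sg_A^2w^2/2+(\beta-y)w},\quad E_B(w,y)=e^{\sg_B^2w^2/2+(\beta+y)w},\quad d\mu(w)=\frac{E_A(w,0)E_B(w,0)\,dw}{2\pi\I\,w^{\rho}},$$
and, with all $w_a$ running over $L$,
\begin{align*}
\Theta_r(\zeta,\omega)&=\frac1{r!}\int\Delta(w)^2\prod_{a=1}^r\frac{\omega-w_a}{\zeta-w_a}\,d\mu(w_a),\qquad\Theta=\Theta_r(0,0),\\
\Theta^\pm(\zeta,\omega)&=\frac1{(r\mp1)!}\int\Delta(w)^2\prod_{a=1}^{r\mp1}\bigl((\zeta-w_a)(\omega-w_a)\bigr)^{\pm1}d\mu(w_a).
\end{align*}

\begin{theorem}\label{Th1}
In model {\bf I}, for $j\ge0$, the levels $-j\le u\le\rho+j$ have joint density proportional to
\begin{equation}\label{dens}
\Delta(x)\Delta(y)\prod_{a=1}^{r+j}e^{-(x_a-\beta)^2/2\sg_A^2-(y_a+\beta)^2/2\sg_B^2},\qquad x=z^{(\rho+j)},\quad y=z^{(-j)},
\end{equation}
on the cone \eqref{inter}. They form a determinantal process, whose kernel at $(u_1,y_1;u_2,y_2)$ is
\begin{equation}\label{kernel}
\begin{aligned}
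-\mathbb H^{u_1-u_2}&(y_1-y_2)+\oint_{\Gamma_0}\!\int_L\frac{\Theta_r(\zeta,\omega)}{(\omega-\zeta)\,\Theta}\left(\frac{\zeta^{\rho-u_1}E_A(\omega,y_2)}{\omega^{\rho-u_2}E_A(\zeta,y_1)}+\frac{\zeta^{u_2}E_B(\omega,y_1)}{\omega^{u_1}E_B(\zeta,y_2)}\right)\frac{d\omega\,d\zeta}{(2\pi\I)^2}\\
&+\int_L\!\int_L\frac{\Theta^+(\zeta,\omega)}{\Theta}\,\frac{E_B(\zeta,y_1)E_A(\omega,y_2)}{\zeta^{u_1}\omega^{\rho-u_2}}\,\frac{d\omega\,d\zeta}{(2\pi\I)^2}\\
&-\oint_{\Gamma_0}\!\oint_{\Gamma_0}\frac{\Theta^-(\zeta,\omega)}{\Theta}\,\frac{\zeta^{\rho-u_1}\omega^{u_2}}{E_A(\zeta,y_1)E_B(\omega,y_2)}\,\frac{d\omega\,d\zeta}{(2\pi\I)^2}.
\end{aligned}
\end{equation}
\end{theorem}

For $\sg_A=\sg_B=1$, formula \eqref{kernel} is the discrete tacnode kernel $\mathbb L^{\rm dTac}_{r,\rho,-\beta}$ of \cite{AJvM3}. For $r=\rho$ and $\sg_A^2=\sg_B^2=\frac12$, formula \eqref{dens} is the density of the coupled GUE-minor process in \cite[Theorem 1.2]{AvM1}.

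Next let $G_N$ be graphs containing necks of depth $N\to\infty$ and fixed type $(r,\rho)$, with $r\ge1$. We assume throughout that, for some $C_0$, all heights in the neck lie in $[-C_0N,C_0N]$, and that $q=q_N\in[1/C_0,1-1/C_0]$. Put
$$D_A=|z^{(\rho+1)}|-|z^{(\rho)}|,\qquad D_B=|z^{(-1)}|-|z^{(0)}|.$$
In model {\bf I} these would be the diagonal entries $A_{r+1,r+1}$ and $B_{r+1,r+1}$. This suggests the parameters
\begin{equation}\label{par}
m_N=\frac{\E D_A+\E D_B}2,\quad\beta_N=\frac{\E D_A-\E D_B}{2\sqrt N},\quad\sg_{A,N}^2=\frac{\Var D_A}N,\quad\sg_{B,N}^2=\frac{\Var D_B}N.
\end{equation}
Let $\hat z^{(u)}$ be obtained from $(z^{(u)}-m_N)/\sqrt N$ by spreading each particle, independently, uniformly over the interval of length $N^{-1/2}$ centred at it. Our main result is the following.

\begin{theorem}\label{Th2}
In model {\bf II}:
\begin{itemize}
\item[(i)] The numbers $\sg_{A,N},\sg_{B,N}$ are bounded. For dominos they are also bounded away from $0$ for large $N$.
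\item[(ii)] If $\beta_N\to\beta\in\R$, $\sg_{A,N}\to\sg_A>0$ and $\sg_{B,N}\to\sg_B>0$, then for every $j$ the array $(\hat z^{(u)})_{-j\le u\le\rho+j}$ converges in total variation to the array of model {\bf I}.
\item[(iii)] If $|\beta_N|\to\infty$, then $((z^{(u)}-m'_N)/\sqrt N)_{-1\le u\le\rho+1}$ is not tight for any choice of real numbers $m'_N$.
\end{itemize}
\end{theorem}

So, when the two variances do not degenerate, the array is tight on the scale $\sqrt N$ exactly when $\beta_N$ is bounded, and all its limit points belong to model {\bf I}. The ratio $\sg_A/\sg_B$ is a parameter that the kernel $\mathbb L^{\rm dTac}$ does not have.

\begin{corollary}\label{Cor}
Let $\eps=1$, let $G_A,G_B$ have no edges, and give ascending dominos the weight $a=1-b/\sqrt{N/2}$, with $b\in\R$. Then Theorem \ref{Th2}(ii) holds with $\beta=b/\sqrt2$ and $\sg_A=\sg_B=\frac12$, for all $r\ge1$ and $\rho\ge0$.
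\end{corollary}

These graphs include the skew-Aztec rectangles.\footnote{In the notation $(n,m,M)$, $(\xi,\eta)$ of \cite{AJvM3}: in Case 1 there, take level $m-\xi/2$, height $\eta/2$ and $N=M-1$. In Case 2, take level $M-1-\xi/2$, height $-\eta/2$ and $N=m$.} For $r=\rho$ they include the double Aztec diamonds, and multiplying the particles by $\sqrt2$ recovers the equivalence of \cite{AvM1}. The corollary also proves, as convergence of point processes, the cases conjectured in \cite{AJvM3}.

The last result reads off the parameters from the two sides separately. A {\em trapezoid} is the right half (columns $0^+,\dots,N^+$) or the left half of a neck of type $(0,0)$, considered by itself. It has $k$ particles on its $k$th level. A graph containing a trapezoid is defined as above, with one exterior graph, and we keep the assumptions on heights and on $q$.

\begin{theorem}\label{Th3}
(a) Let $G_N$ contain a trapezoid of depth $N$, and let $X$ be the particle on its first level. Suppose $\Var X/N\to\sg^2>0$; for dominos this always holds along subsequences. Centre the first $k$ levels at $\E X$, then rescale and spread them as above. They converge in total variation to the spectra of the first $k$ minors of $\sg\,$GUE.

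(b) Take two graphs containing a right and a left trapezoid of depth $N+r$, with first particles $X_A$ and $X_B$. Remove the $2r$ columns next to each short side, and join the two graphs by a strip into a neck of type $(r,\rho)$. Then Theorem \ref{Th2}(ii) holds for the new graph with $X_A,X_B$, taken in the two original models, in place of $D_A,D_B$ in \eqref{par}.
\end{theorem}

Thus any two nondegenerate turning points, with the same $\eps$ and $q$, can be glued, and a vertical shift of one of them produces any desired $\beta$. Part (a) extends \cite{AG} to dominos, to domains with holes, and to arbitrary weights outside the trapezoid. We do not treat growing $r$ or $\rho$, or periodic weights inside the neck, which can change the limit \cite{BB}.

Following \cite{AG}, we condition on the rows at macroscopic distance and use double-dimer cycles to control their fluctuations. In \cite{AG} the cycles are counted by means of bulk universality for lozenge tilings. We count them instead by a Coulomb gas estimate that uses only planarity of the exterior. Gluing two turning points also needs a local limit theorem with tail bounds, which we derive from discrete log-concavity.

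Section 2 proves Theorem \ref{Th1}. Section 3 contains the combinatorics of necks, and Section 4 the character identities. Section 5 finds the limit for fixed end rows, and Section 6 shows that the end rows concentrate. Section 7 puts these together.

\section{The coupled matrix model}

\begin{proof}[Proof of Theorem \ref{Th1}]
{\em Step 1: the density.} We use two classical Jacobians \cite{Bar,FR}. Let $Y$ be Hermitian with simple spectrum $z$, and let $w_a$ be the squared moduli of the coordinates of a vector $V$ in an eigenbasis. Lebesgue measure in $V$ becomes a multiple of Lebesgue measure in $w>0$. The matrix $Y+VV^*$, and the matrix $Y$ bordered by $V$ and a real corner $c$, have characteristic polynomials
$$\prod_a(t-z_a)-\sum_aw_a\prod_{b\ne a}(t-z_b),\qquad(t-c)\prod_a(t-z_a)-\sum_aw_a\prod_{b\ne a}(t-z_b).$$
In both cases, evaluating at $t=z_a$ shows that the roots $z'$ range bijectively over $\{z'\succ z\}$. The coefficients are affine in $w$, or in $(w,c)$, with determinant $\pm\Delta(z)$. The map from roots to coefficients has Jacobian $\pm\Delta(z')$. So Lebesgue measure becomes a multiple of $\mathbf 1_{z\prec z'}\,\Delta(z')\,dz'/\Delta(z)$.

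Lebesgue measure in $Y_0$ gives $\Delta(z^{(0)})^2dz^{(0)}$. Moving outwards in both directions, the Jacobians telescope to $\Delta(x)\Delta(y)$. The density of the matrix entries is the Gaussian factor in \eqref{dens}. This proves \eqref{dens}.

\medskip
{\em Step 2: the kernel as a finite sum.} For $-j\le k<r$ and $0\le l<j$, put
\begin{align*}
\cB_k(u,y)&=\int_L\zeta^{k-u}E_B(\zeta,y)\frac{d\zeta}{2\pi\I},&P_l(u,y)&=\oint_{\Gamma_0}\frac{\zeta^{\rho-u+l}}{E_A(\zeta,y)}\frac{d\zeta}{2\pi\I},\\
\cA_k(u,y)&=\int_L\omega^{k+u-\rho}E_A(\omega,y)\frac{d\omega}{2\pi\I},&Q_l(u,y)&=\oint_{\Gamma_0}\frac{\omega^{u+l}}{E_B(\omega,y)}\frac{d\omega}{2\pi\I}.
\end{align*}
The functions $\cB_k(-j,\cdot)$ and $\cA_k(\rho+j,\cdot)$ are, up to sign, the first $r+j$ derivatives of the two Gaussian densities, starting from order $0$. So \eqref{dens} is proportional to $\det\cB_k(-j,y_a)\det\cA_k(\rho+j,x_a)$. Each interlacing condition between consecutive levels $z,z'$ is $\det\mathbf 1_{z'_a>z_b}$, completed by a row or column of ones when the sizes differ. The completions describe virtual particles, as in \cite{BFPS}. One enters at each level $\rho+l+1$, and one leaves after each level $-l-1$. Adjoining an isolated state for each of them gives $r+2j$ particles on every level.

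Restrict all particles to $[-R,R]$. The Eynard--Mehta theorem \cite{BR} says that such a product of determinants defines a determinantal process. Its kernel is $-\mathbb H^{u_1-u_2}(y_1-y_2)+\sum S_a(u_1,y_1)(\mathsf G^{-1})_{ba}T_b(u_2,y_2)$. Here the $S_a$ are the sources propagated to the right, the $T_b$ are the sinks propagated to the left, and $\mathsf G_{ab}=\langle S_a,T_b\rangle$ is the total weight from source $a$ to sink $b$. The sum does not change under changes of basis among sources or among sinks.

The virtual sources propagate to $\oint\zeta^{\rho-u+l}e^{(y+R)\zeta}d\zeta/2\pi\I$. These are unitriangular combinations of the $P_l$, so we may replace them by the $P_l$. Likewise the virtual sinks may be replaced by the $Q_l$. Now let $R\to\infty$. The other sources and sinks converge to $\cB_k$ and $\cA_k$. With $\mu_k=\int_Lw^kd\mu$, Laplace inversion gives
$$\langle\cB_k,\cA_{k'}\rangle=\mu_{k+k'},\qquad\langle P_l,\cA_k\rangle=\langle\cB_k,Q_l\rangle=\delta_{k,-l-1},\qquad\langle P_l,Q_{l'}\rangle=0.$$
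Put $\tilde\cB_k=\cB_k-\sum_l\mu_{k-l-1}P_l$ and $\tilde\cA_k=\cA_k-\sum_l\mu_{k-l-1}Q_l$. Use the sources $P_l$, $\tilde\cB_{-l-1}$, $\tilde\cB_k$ and the sinks $\cA_{-l-1}$, $Q_l$, $\tilde\cA_k$, with $0\le k<r$. Then $\mathsf G=\diag(I,I,\mathsf M)$, where $\mathsf M=(\mu_{k+k'})_{0\le k,k'<r}$. Its determinant $\Theta$ is nonzero, being proportional to the mass of \eqref{dens}. So the kernel is $-\mathbb H^{u_1-u_2}$ plus
\begin{equation}\label{finite}
\sum_l\bigl(P_l\otimes\cA_{-l-1}+\tilde\cB_{-l-1}\otimes Q_l\bigr)+\sum_{k,k'=0}^{r-1}(\mathsf M^{-1})_{kk'}\,\tilde\cB_k\otimes\tilde\cA_{k'}.
\end{equation}

\medskip
{\em Step 3: the integrals.} Let $\mathcal K(\zeta,\omega)=\sum(\mathsf M^{-1})_{kk'}\zeta^k\omega^{k'}$. Andr\'eief's formula for bordered Hankel determinants gives the standard identities (cf.\ \cite{BDS})
\begin{gather*}
\mathcal K(\zeta,\omega)=\frac{\Theta^+(\zeta,\omega)}\Theta,\qquad\frac1{\omega-\zeta}-\int\frac{\mathcal K(w,\omega)}{w-\zeta}\,d\mu(w)=\frac{\Theta_r(\zeta,\omega)}{(\omega-\zeta)\Theta},\\
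\int\frac{d\mu(w)}{(w-\zeta)(w-\omega)}-\iint\frac{\mathcal K(w,w')\,d\mu(w)\,d\mu(w')}{(w-\zeta)(w'-\omega)}=\frac{\Theta^-(\zeta,\omega)}\Theta.
\end{gather*}
On our levels $P_l=Q_l=0$ for $l\ge j$, so the sums over $l$ can be done with $\sum_{l\ge0}\zeta^lw^{-l-1}=1/(w-\zeta)$. The terms $P\otimes\cA$, $\cB\otimes Q$, $\cB\otimes\cA$ and $P\otimes Q$ in \eqref{finite} then become, in this order, the four integrals in \eqref{kernel}.
\end{proof}

\section{Necks and doubly interlacing arrays}

From now on $K=N+r$. Unless stated otherwise, the constants $C$ and $O(\cdot)$ depend only on $r,\rho,C_0$ and the number of levels under study. We allow $r=0$.

For a column $t$, let $p^t$ list the heights of its vertices covered by matched rungs, so that $z^{(u)}=p^{u^+}$. The {\em end rows} are $\Xi=p^{(-N)^-}$ and $\Lb=p^{(\rho+N)^+}$. Call an array $(p^t)$ {\em admissible} if its rows are strictly decreasing, lie in the lattices of their columns, have $n_u$ entries at level $u$, and satisfy
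\begin{equation}\label{adm}
p^{(u-1)^+}\succ p^{u^-}\ (u\le0),\qquad p^{(u-1)^+}\prec p^{u^-}\ (u>0),\qquad p^{u^+}_i-p^{u^-}_i=\pm\tfrac\eps2.
\end{equation}
Its weight is the product of the weights of its rungs. This definition does not mention the walls of the neck. Let $Z(\Lb,\Xi)$ be the total weight of the admissible arrays with given end rows. Let $W_A(\Lb)$ and $W_B(\Xi)$ be the total weights of the perfect matchings of $G_A\setminus\Lb$ and $G_B\setminus\Xi$.

\begin{lemma}\label{Gibbs}
The end rows have law proportional to $W_A(\Lb)W_B(\Xi)Z(\Lb,\Xi)$. Given them, the law of $(p^t)$ is proportional to the weight, on all admissible arrays with these end rows.
\end{lemma}

\begin{proof}
The links between $(u-1)^+$ and $u^-$ form a path. After the particles are deleted, this path has a perfect matching, necessarily unique, if and only if all its pieces are even. This means that the particles alternate between the two columns, starting in the column of the top end of the path and finishing in that of the bottom end. By \eqref{table}, this is the interlacing in \eqref{adm}, and it gives the numbers $n_u$. Disjoint rungs are ordered in the same way at both ends, which is the last condition.

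It remains to see that an admissible array with end rows in the neck stays between the walls. Start from the last column and move left. By \eqref{adm} and \eqref{table}, the distance from the highest particle up to the top wall does not decrease until column $0^+$ is reached. The same holds from the first column to $0^-$. For the lowest particle and the bottom wall, the two inductions reach $\rho^+$ and $\rho^-$.
\end{proof}

For a column $t$ equal to or to the right of $\rho^+$, a {\em right array} consists of rows from $t$ to the last column, satisfying \eqref{adm}. It also stays between the walls. Let $f^t_\Lb(p)$ be the total weight of the right arrays from $p$ to $\Lb$. Define $f^t_\Xi$ similarly, for $t$ equal to or to the left of $0^-$. Every statement about the right side has a mirror image on the left, with the same proof.

Given two rows $\Lb,\Lb'$ of equal length, merge them with multiplicity in decreasing order. Let $\Lb_o$ and $\Lb_e$ be the entries of odd and of even rank.

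\begin{lemma}\label{ops}
(a) The function $f=f^t_\Lb$ satisfies $f(p)f(p')\le f(\lfloor\frac{p+p'}2\rfloor)f(\lceil\frac{p+p'}2\rceil)$, with entrywise rounding in the lattice of $t$.

(b) If $f=f^{\rho^+}_\Lb$ and $f(p^*)>0$, then $f(p^*)\ge e^{-CN\log N}\sum_pf(p)$.

(c) If $Z(\Lb,\Xi)$ and $Z(\Lb',\Xi')$ are positive, then so are $Z(\Lb_o,\Xi_o)$ and $Z(\Lb_e,\Xi_e)$.
\end{lemma}

\begin{proof}
(a) This is a variant of Schur log-concavity \cite{LPP}. We use the discrete Pr\'ekopa--Leindler inequality \cite{KL,HKS}: if $F_1,\dots,F_4:\Z^d\to[0,\infty)$ satisfy $F_1(x)F_2(y)\le F_3(\lfloor\frac{x+y}2\rfloor)F_4(\lceil\frac{x+y}2\rceil)$ for all $x,y$, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$.

Shift each column to $\Z$. Every condition on an array then has the form $X\ge Y+c$, for two entries $X,Y$ and an integer $c$. Such conditions survive rounded averaging. The weight is the exponential of an affine function of the entries, so the product of two weights is preserved. Apply the inequality to the intermediate rows.

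(b) In each condition $X\ge Y+c$, the entry $X$ has at most as many entries above it in its row as $Y$ has, and at least as many below it. Fix a right array $P^*$ starting from $p^*$, and let $P$ be any right array. First replace the top $r$ entries of each row of $P$ by their maxima with the corresponding entries of $P^*$. Then replace the bottom $r$ entries by their minima with those of $P^*$. By the observation just made, both steps preserve all conditions. The result runs from $p^*$ to $\Lb$. At most $CN$ entries have changed, each with at most $CN$ possible values. So the map is at most $e^{CN\log N}$-to-one, and changes weights by a factor at most $e^{CN}$.

(c) Let $h_t(x)=\#\{i:p^t_i>x\}$. Distinctness says $h_t(x-1)-h_t(x)\le1$. The relation $p^t\prec p^{t'}$ says $0\le h_{t'}-h_t\le1$. The rung condition says $h_{u^-}(x+\frac\eps2)\le h_{u^+}(x)\le h_{u^-}(x-\frac\eps2)$. Merging two arrays row by row and splitting by rank gives the counting functions $\lceil\frac{h+h'}2\rceil$ and $\lfloor\frac{h+h'}2\rfloor$. These satisfy the same inequalities.
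\end{proof}

\section{Notation and character identities}

For a row $p$ of length $k$ and $\theta\in\R^k$, let
$$\chi_p(\theta)=\frac{\det(e^{\I\theta_ap_b})}{\prod_{a<b}2\I\sin\frac{\theta_a-\theta_b}2},\qquad\text{so that}\quad\chi_p(0)=\frac{\Delta(p)}{\prod_{i<k}i!}.$$
Up to a possible factor $\det^{1/2}$, this is an irreducible character of $U(k)$. The $\chi_p$ are linearly independent. We need the branching rules
\begin{equation}\label{branch}
\chi_{p'}(\theta,\eta)=\sum_{p\prec p'}e^{\I\eta(|p'|-|p|)}\chi_p(\theta)\quad(\eta\in\R),\qquad\chi_\Lb(\theta,\eta)=\sum_{\kappa,\nu}c_{\kappa\nu}\chi_\kappa(\theta)\chi_\nu(\eta)\quad(\eta\in\R^N),
\end{equation}
where $c_{\kappa\nu}\ge0$. We also need the Harish-Chandra formula, with $U$ a Haar unitary matrix:
\begin{equation}\label{HC}
\frac{\chi_p(\theta)}{\chi_p(0)}=\E\,e^{\I\tr(\diag(\theta)\,U\diag(p)U^*)}\prod_{a<b}\frac{(\theta_a-\theta_b)/2}{\sin((\theta_a-\theta_b)/2)}.
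\end{equation}

Let $\xi$ be the displacement along a rung, traversed towards the strip. On the right it equals $-\frac\eps2$ with probability $q$, and $\frac\eps2$ otherwise. On the left it has the opposite sign. Put $\phi(\theta)=\E e^{\I\theta\xi}$. Expanding the determinant by columns gives
\begin{equation}\label{Pieri}
\chi_p(\theta)\prod_a\phi(\theta_a)=\E\,\chi_{p+(\xi_1,\dots,\xi_k)}(\theta),
\end{equation}
with independent copies $\xi_a$; terms with two equal entries vanish. Suppose column $t$ carries $k$ particles and is separated from the end column by $N_t$ layers of rungs. Iterating \eqref{branch} and \eqref{Pieri}, and using $\phi(0)=1$, we get
\begin{equation}\label{gen}
\sum_pf^t_\Lb(p)\chi_p(\theta)=\chi_\Lb(\theta,0,\dots,0)\prod_{a=1}^k\phi(\theta_a)^{N_t}.
\end{equation}

Write $\bar\Lb$ and $\var(\Lb)$ for the mean and variance of the entries of $\Lb$. Define
\begin{equation}\label{mv}
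m(\Lb)=\bar\Lb+N\,\E\xi,\qquad v(\Lb)=\frac{\var(\Lb)}N-\frac N{12}+N\Var\xi,
\end{equation}
and likewise $m(\Xi),v(\Xi)$, with the left $\xi$. The entries are at least $1$ apart, so $\var(\Lb)\ge(K^2-1)/12$. Hence
\begin{equation}\label{vbound}
\eps Nq(1-q)-1\le v(\Lb)\le CN.
\end{equation}

\begin{lemma}\label{Zlem}
We have $Z(\Lb,\Xi)\le N^C\chi_\Lb(0)\chi_\Xi(0)$. If $Z(\Lb,\Xi)>0$, then $Z(\Lb,\Xi)\ge e^{-CN\log N}\chi_\Lb(0)\chi_\Xi(0)$.
\end{lemma}

\begin{proof}
Take $t=\rho^+$ and $\theta=0$ in \eqref{gen}. Since $1\le\chi_p(0)\le N^C$, the sum $\sum_pf^t_\Lb(p)$ lies between $N^{-C}\chi_\Lb(0)$ and $\chi_\Lb(0)$. The same holds for $\Xi$ and $t=0^-$. There are at most $N^C$ choices for the rows in between, which gives the upper bound. For the lower bound, keep the rows from $0^-$ to $\rho^+$ of one admissible array, and apply Lemma \ref{ops}(b) on both sides.
\end{proof}

\begin{lemma}\label{mom}
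Let $d=|p^{(\rho+1)^-}|-|p^{\rho^+}|$, so that $D_A=d+O(1)$. Given $\Lb$ and $p=p^{\rho^+}$, the variable $d$ has mean $m(\Lb)+O(1)$ and variance $v(\Lb)+O(1)$.
\end{lemma}

\begin{proof}
Write \eqref{gen} for $t=(\rho+1)^-$, in variables $(\theta,\eta)\in\R^r\times\R$; here $N_t=N$. Take the coefficient of $\chi_p(\theta)$. By the first rule in \eqref{branch}, the left side gives a multiple of the conditional characteristic function of $d$ at $\eta$. By the second rule and \eqref{Pieri}, the right side gives $\phi(\eta)^N\sum_\nu c_\nu\chi_\nu(\eta,0,\dots,0)$, with $c_\nu\ge0$.

The rows $\nu$ that occur have length $N$ and arise from $\Lb$ by $r$ interlacing steps. So $\Lb_i\ge\nu_i\ge\Lb_{i+r}$, and $\sum_i|\Lb_i-\nu_i|=O(N)$. It follows that $\bar\nu=\bar\Lb+O(1)$ and $\var(\nu)=\var(\Lb)+O(N)$.

By \eqref{branch}, $\chi_\nu(\eta,0,\dots,0)/\chi_\nu(0)$ is a characteristic function. The variable $\sum_i\nu_i|U_{1i}|^2$ has mean $\bar\nu$ and variance $\var(\nu)/(N+1)$. So by \eqref{HC} the corresponding law has mean $\bar\nu$ and variance $\var(\nu)/(N+1)-(N-1)/12$. The law of $d$ is a mixture of these laws, convolved with $N$ copies of $\xi$. This gives the result.
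\end{proof}

\section{The density for fixed end rows}

\begin{proposition}\label{fixed}
Let $\Lb=\Lb_N$ and $\Xi=\Xi_N$ be deterministic rows in the end columns, and $m_N$ real numbers, with
\begin{equation}\label{hyp}
\frac{m(\Lb)-m_N}{\sqrt N}\to\beta,\quad\frac{m(\Xi)-m_N}{\sqrt N}\to-\beta,\quad\frac{v(\Lb)}N\to\sg_A^2>0,\quad\frac{v(\Xi)}N\to\sg_B^2>0.
\end{equation}
Then $Z(\Lb,\Xi)\ge N^{-C}\chi_\Lb(0)\chi_\Xi(0)$ for large $N$. Under the law proportional to the weight, $(\hat z^{(u)})_{-j\le u\le\rho+j}$ converges in total variation to \eqref{dens}.
\end{proposition}

Fix $j\ge1$, and put $k=r+j$ and $f=f_\Lb^{(\rho+j)^+}$. For $x\in\R^k$, let $[x]$ be the lattice point nearest to $m_N+\sqrt Nx$. Define
$$F_N(x)=N^{k(k+1)/4}\frac{f([x])}{\chi_\Lb(0)},\qquad F(x)=c_F\,\Delta(x)\prod_{a=1}^ke^{-(x_a-\beta)^2/2\sg_A^2}.$$
The constant $c_F>0$ is chosen so that $\Delta F/\prod_{i<k}i!$ is a probability density on $\mathcal W=\{x_1>\dots>x_k\}$.

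\begin{lemma}\label{LLT}
Under \eqref{hyp}, $F_N\to F$ locally uniformly on $\mathcal W$. Moreover there are $c_1,c_2>0$ with $F_N(x)\le c_1e^{-c_2\|x\|}$ on $\R^k$ for all large $N$.
\end{lemma}

\begin{proof}
{\em Step 1: weak convergence.} This step follows the idea of \cite{GP,No}. By \eqref{gen}, $f(p)\chi_p(0)/\chi_\Lb(0)$ is a probability distribution. Let $p$ have this law, and put $X=U\diag(p)U^*$. Let $X_\Lb$ be the $k\times k$ corner of a Haar conjugate of $\diag(\Lb)$. By \eqref{HC} and \eqref{gen}, for small $\theta$,
\begin{equation}\label{cf}
\E e^{\I\tr(\diag(\theta)X)}=\E e^{\I\tr(\diag(\theta)X_\Lb)}\prod_{a=1}^k\Bigl(\frac{\theta_a/2}{\sin(\theta_a/2)}\Bigr)^{K-k}\phi(\theta_a)^{N_t},
\end{equation}
where $N_t=N+O(1)$. Let $g_1,\dots,g_K$ be independent standard complex Gaussian vectors in $\mathbb C^k$, and $S=\frac1K\sum g_ig_i^*$. Then $X_\Lb-\bar\Lb$ has the law of
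$$S^{-1/2}\Bigl(\frac1K\sum_i(\Lb_i-\bar\Lb)(g_ig_i^*-I)\Bigr)S^{-1/2}.$$
We have $S\to I$ in probability, and $g_ig_i^*-I$ has the covariance of the GUE. The coefficients $(\Lb_i-\bar\Lb)/(K\sqrt N)$ are $O(N^{-1/2})$. By the Lindeberg theorem, $(X_\Lb-\bar\Lb)/\sqrt N$ tends to $\kappa\,$GUE along any subsequence on which $\var(\Lb)/(KN)\to\kappa^2$.

Now replace $\theta$ by $\theta/\sqrt N$ in \eqref{cf} and expand the product to second order. It supplies the remaining terms of \eqref{mv}. Since $X$ is unitarily invariant, L\'evy's theorem gives $(X-m_N)/\sqrt N\to\beta+\sg_A\,$GUE in law. Passing to eigenvalues and dividing by $\Delta$, we conclude:
\begin{itemize}
\item[$(*)$] for every closed cube $Q\subset\mathcal W$, the average of $F_N$ over the rescaled lattice points of $Q$ tends to the average of $F$ over $Q$.
\end{itemize}

{\em Step 2: a concave extension.} We claim that if a lattice point $p$ is a convex combination $\sum t_ip_i$ of lattice points with $f(p_i)>0$, then $f(p)\ge\prod f(p_i)^{t_i}$. This is a known property of discretely convex functions \cite{Mu}, and here is a proof. The possible vectors $(t_i)$ form a rational polytope, so we may assume them rational. We then have a finite multiset of lattice points with mean $p$. Whenever two of them differ by at least $2$ in some coordinate, replace them by their two rounded averages. The mean is unchanged, the sum of squared norms decreases, and by Lemma \ref{ops}(a) the product of the values of $f$ does not decrease. When the process stops, each coordinate takes at most two consecutive values and has its mean in the lattice. So all points equal $p$, which proves the claim.

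Therefore $\log F_N$, restricted to the rescaled lattice, extends to a concave function $\psi_N:\R^k\to[-\infty,\infty)$, namely its least concave majorant.

\medskip
{\em Step 3: local convergence.} Fix $x\in\mathcal W$ and $\delta>0$, and write $\lambda=\log F(x)$. Work in a ball about $x$ on which $|\log F-\lambda|<\delta$. Place a small cube inside each of the $2^k$ open orthants about $x$. By $(*)$, for large $N$ each of them contains a lattice point where $\psi_N\ge\lambda-2\delta$. The convex hull of these points contains a fixed cube centred at $x$, which we call $3Q$. So $\psi_N\ge\lambda-2\delta$ on $3Q$.

By $(*)$ again, the concentric cube $Q$ contains a lattice point $w$ with $\psi_N(w)\le\lambda+2\delta$. For $y\in Q$ we have $2w-y\in3Q$, so
$$\psi_N(y)\le2\psi_N(w)-\psi_N(2w-y)\le\lambda+6\delta.$$
Thus $\psi_N\to\log F$ locally uniformly on $\mathcal W$.

Finally, $\log F$ is strictly concave and has its maximum at a point $x_0\in\mathcal W$. On a small sphere about $x_0$, the function $\psi_N$ is therefore below $\psi_N(x_0)$ by a fixed amount for large $N$. Concavity along rays from $x_0$ gives the exponential bound.
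\end{proof}

\begin{proof}[Proof of Proposition \ref{fixed}]
We may assume $j\ge1$. Sum over all rows except $z^{(-j)},\dots,z^{(\rho+j)}$. The total weight of the arrays with these rows is
\begin{equation}\label{prod}
f_\Xi^{(-j)^+}(z^{(-j)})\;f_\Lb^{(\rho+j)^+}(z^{(\rho+j)})\prod_{u=-j+1}^{\rho+j}T_u(z^{(u-1)},z^{(u)}).
\end{equation}
Here $T_u$ sums the rung weights at level $u$ over the admissible rows $p^{u^-}$. We have $0\le T_u\le1$. When all entries of its two arguments are more than $2$ apart, $T_u$ is the indicator of the interlacing in \eqref{inter}.

Rescale \eqref{prod} and multiply it by $N^{k(k+1)/2}/(\chi_\Lb(0)\chi_\Xi(0))$. By Lemma \ref{LLT} and its mirror image, the result converges almost everywhere to a positive multiple of \eqref{dens}. Where it is nonzero, all intermediate entries lie within $O(N^{-1/2})$ of the interval spanned by the entries of the two outer rows. The exponential bounds therefore give an integrable majorant. Dominated convergence yields convergence in $L^1$, hence in total variation after normalization. The total mass has a positive limit, which gives the lower bound on $Z$.
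\end{proof}

\section{Concentration of the end rows}

\begin{proposition}\label{conc}
For any graph containing a neck of large depth $N$, there are numbers $m_A,v_A$ such that
$$\BP\bigl(|m(\Lb)-m_A|>N^{1/3}\ \text{ or }\ |v(\Lb)-v_A|>N^{2/3}\bigr)\le e^{-N^{1/7}}.$$
The same holds for $\Xi$, with numbers $m_B,v_B$.
\end{proposition}

\begin{proof}
Take two independent matchings, with end rows $(\Lb,\Xi)$ and $(\Lb',\Xi')$. Define {\em charges} $e_x=\mathbf 1_\Lb(x)-\mathbf 1_{\Lb'}(x)$ on the last column; they sum to $0$. With $\ell=C_0N+1$, put
$$S_1=\sum_xe_x\,\frac x\ell,\qquad S_2=\sum_xe_x\Bigl(\frac x\ell\Bigr)^2.$$
By \eqref{mv},
\begin{equation}\label{diff}
|m(\Lb)-m(\Lb')|\le C|S_1|,\qquad|v(\Lb)-v(\Lb')|\le C(|S_1|+|S_2|).
\end{equation}

{\em Step 1: sorting does not decrease the exterior weight.} We claim that
\begin{equation}\label{sort}
W_A(\Lb)W_A(\Lb')\le W_A(\Lb_o)W_A(\Lb_e).
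\end{equation}
This is the path-swapping inequality familiar from total positivity \cite{RS,LPP} and from cluster swapping \cite{Sh}. Superpose perfect matchings of $G_A\setminus\Lb$ and $G_A\setminus\Lb'$. We obtain double edges, cycles, and disjoint paths that pair up the charged vertices. All vertices of the column have the same colour, so each path joins opposite charges. The paths stay outside the open disc, so by planarity the pairing is noncrossing. Hence each path joins a charged vertex of odd rank to one of even rank.

The row $\Lb_o$ consists of $\Lb\cap\Lb'$ and the charged vertices of odd rank. Exchange the two matchings along each path whose end of odd rank lies in $\Lb'$. This gives perfect matchings of $G_A\setminus\Lb_o$ and $G_A\setminus\Lb_e$, with the same product of weights. For fixed $\Lb,\Lb'$ the map is injective, because the paths are unchanged. This proves \eqref{sort}.

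\medskip
{\em Step 2: sorting gains Coulomb energy.} Let $\mathcal E(e)=-\sum_{x\ne y}e_xe_y\log|x-y|$, and let $\tilde e=\mathbf 1_{\Lb_o}-\mathbf 1_{\Lb_e}$. Sorting preserves $\mathbf 1_\Lb+\mathbf 1_{\Lb'}$, so
$$\frac{\Delta(\Lb)\Delta(\Lb')}{\Delta(\Lb_o)\Delta(\Lb_e)}=\exp\Bigl(\frac{\mathcal E(\tilde e)-\mathcal E(e)}4\Bigr).$$
The charges $\tilde e$ alternate. So each sum $\sum_{y>x}\tilde e_y\log(y-x)$ is at most $\log2\ell$ in absolute value, and $|\mathcal E(\tilde e)|\le CN\log N$.

Let $\varrho(s)=e_x$ for $|s-x|<\frac12$. Averaging $\log|s-t|$ over two distinct unit cells changes $\log|x-y|$ by $O(|x-y|^{-2})$, and each diagonal cell contributes $O(1)$. So the logarithmic energy of $\varrho$ is $\mathcal E(e)+O(N)$. We use the Chebyshev expansion $-\log|s-t|=\log2+\sum_{n\ge1}\frac2nT_n(s)T_n(t)$ on $[-1,1]$. Since $\int\varrho=0$, it gives
$$-\iint\log|s-t|\,\varrho(s)\varrho(t)\,ds\,dt=\sum_{n\ge1}\frac2n\Bigl(\int T_n(s/\ell)\varrho(s)\,ds\Bigr)^2\ge2S_1^2+4S_2^2.$$
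Therefore
\begin{equation}\label{gain}
\frac{\Delta(\Lb)\Delta(\Lb')}{\Delta(\Lb_o)\Delta(\Lb_e)}\le\exp\Bigl(CN\log N-\frac{S_1^2+S_2^2}2\Bigr).
\end{equation}

{\em Step 3: a large deviation bound.} Suppose both pairs of end rows have positive probability. By Lemma \ref{ops}(c), the lower bound of Lemma \ref{Zlem} applies to $(\Lb_o,\Xi_o)$ and $(\Lb_e,\Xi_e)$. Combine Lemmas \ref{Gibbs} and \ref{Zlem} with \eqref{sort}, \eqref{gain} and their mirror images. This gives
$$\BP(\Lb,\Xi)\,\BP(\Lb',\Xi')\le\BP(\Lb_o,\Xi_o)\,\BP(\Lb_e,\Xi_e)\,e^{CN\log N-(S_1^2+S_2^2)/2}\le e^{CN\log N-(S_1^2+S_2^2)/2}.$$
There are at most $e^{CN}$ quadruples of end rows. So, for $T=C_1\sqrt{N\log N}$ with $C_1$ large enough,
\begin{equation}\label{LD}
\BP(S_1^2+S_2^2>T^2)\le e^{-N\log N}.
\end{equation}
By \eqref{diff}, this is enough for $v$. For $m$ it is not, since $T$ exceeds $\sqrt N$.

\medskip
{\em Step 4: flipping cycles.} Superpose the two matchings of the whole graph $G$. Given the resulting double edges and cycles, each cycle is divided between the two matchings in one of two ways, independently and with equal probabilities. Changing the division of a cycle $\gamma$ reverses the charges on it. So, given the cycles,
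$$S_1=\sum_\gamma\pm w_\gamma,\qquad w_\gamma=\Bigl|\sum_{x\in\gamma}e_x\,\frac x\ell\Bigr|,$$
with independent fair signs. At most $2K$ cycles carry charges.

Orient $\gamma$ from one colour class to the other along edges of the first matching, and in the opposite sense along edges of the second. At a charged vertex, $\gamma$ crosses the boundary circle of the disc, in a direction given by the charge. At an uncharged vertex of the last column it does not cross. By the Jordan curve theorem, the charges on $\gamma$ alternate along the column. Hence $w_\gamma\le2$.

With conditional probability at least $4^{-K}$ all the relevant signs are positive, and then $S_1=\sum w_\gamma$. So \eqref{LD} gives
$$\BP\Bigl(\sum_\gamma w_\gamma>T\Bigr)\le4^Ke^{-N\log N}.$$
Outside this event, $\sum w_\gamma^2\le2T$. Hoeffding's inequality now yields
$$\BP(|S_1|>s)\le2e^{-s^2/4T}+4^Ke^{-N\log N}.$$
For $s=N^{1/3}/C$, the exponent $s^2/4T$ is of order $N^{1/6}/\sqrt{\log N}$.

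To finish, let $m_A,v_A$ be medians of $m(\Lb),v(\Lb)$. For independent copies $Y,Y'$ with median $y$, one has $\BP(|Y-y|>s)\le2\BP(|Y-Y'|>s)$. The proposition follows from this, \eqref{diff} and \eqref{LD}.
\end{proof}

\section{Equivalence of the two models}

\begin{proof}[Proof of Theorem \ref{Th2}]
The variables $m(\Lb)$ and $v(\Lb)$ are $O(N)$. So Lemma \ref{mom} and Proposition \ref{conc} give
\begin{equation}\label{match}
\E D_A=m_A+O(N^{1/3}),\qquad\Var D_A=v_A+O(N^{2/3}),
\end{equation}
and likewise for $B$. Part (i) follows from \eqref{vbound}.

For (ii), call a pair of end rows {\em good} if it avoids both exceptional events of Proposition \ref{conc}. The end rows are good with probability tending to $1$. By \eqref{match}, every sequence of good pairs satisfies \eqref{hyp}. By Lemma \ref{Gibbs} and Proposition \ref{fixed}, the conditional law of $(\hat z^{(u)})$ therefore converges to \eqref{dens} in total variation along every such sequence. So it converges uniformly over good pairs. Averaging over the end rows and using Theorem \ref{Th1} proves (ii).

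For (iii), note that $D_A-D_B$ is a linear function of the levels $-1,\dots,\rho+1$, unchanged by a common translation. By (i), $(D_A-D_B)/\sqrt N$ has bounded variance, while its mean $2\beta_N$ diverges. So it is not tight.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Both end columns consist entirely of particles. So $\Lb$ and $\Xi$ are blocks of $K$ consecutive sites. By \eqref{table}, the bottom of the last column and the top of the first are within $O(1)$ of the two corner columns' bottom and top ends. For skew-Aztec rectangles, the jumps at the two corners are $\pm\frac12$, so $\bar\Lb-\bar\Xi=O(1)$; this is the position of the corners intended in the corollary. Also $q=\frac12-b/\sqrt{2N}+O(1/N)$. Formula \eqref{mv} then gives
$$m(\Lb)-m(\Xi)=b\sqrt{2N}+O(1),\qquad v(\Lb)=v(\Xi)=\frac N4+O(1).$$
By \eqref{match}, $\beta_N\to b/\sqrt2$ and $\sg_{A,N},\sg_{B,N}\to\frac12$.
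\end{proof}

\noindent{\em Remark:} Corollary \ref{Cor} is thus to be read with bounded jumps at the corners. If instead the two blocks are offset by $\bar\Lb-\bar\Xi=2h\sqrt N+o(\sqrt N)$, the same computation gives $\beta=h+b/\sqrt2$.

\begin{proof}[Proof of Theorem \ref{Th3}]
(a) Put $r=\rho=0$ and delete the left half in Sections 3 to 6. Now $Z(\Lb)=\chi_\Lb(0)$ exactly, by \eqref{gen}, and no argument about the right half uses the left one. So Lemma \ref{LLT}, Proposition \ref{conc} and \eqref{match} hold, with $D_A=X$. The proofs of Proposition \ref{fixed} and Theorem \ref{Th2}(ii) give the limiting density proportional to $\Delta(x)\prod e^{-x_a^2/2\sg^2}$ on the interlacing cone. By Step 1 of Section 2, this is the law of the minors of $\sg\,$GUE.

(b) In the two original graphs, the end rows have laws $\BP_A\propto W_A(\Lb)\chi_\Lb(0)$ and $\BP_B\propto W_B(\Xi)\chi_\Xi(0)$. Define good pairs using Proposition \ref{conc} for these laws; replacing the depth $N+r$ by $N$ changes \eqref{mv} only by $O(1)$. By \eqref{match} for $X_A$ and $X_B$, good pairs satisfy \eqref{hyp}. In the glued graph, Lemma \ref{Gibbs} gives
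$$\BP(\Lb,\Xi)\propto\BP_A(\Lb)\,\BP_B(\Xi)\,\frac{Z(\Lb,\Xi)}{\chi_\Lb(0)\chi_\Xi(0)}.$$
The last factor is at most $N^C$ by Lemma \ref{Zlem}. On good pairs it is at least $N^{-C}$ for large $N$, by Proposition \ref{fixed}. So in the glued graph the end rows fail to be good with probability $O(N^{2C}e^{-N^{1/7}})$, which tends to $0$. The proof of Theorem \ref{Th2}(ii) now applies.
\end{proof}

\end{document}
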